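# The Gromov–Hausdorff limit of a Calabi–Yau degeneration is its essential skeleton

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the rescaled Ricci-flat metrics on a collapsing polarized degeneration of Calabi–Yau manifolds converge to a metric space homeomorphic to the essential skeleton. The collapse is governed by a canonical retraction of the Berkovich space. For maximal degenerations, outside a closed set of Hausdorff codimension at least two, this retraction is an affinoid torus fibration and the limit is a smooth Monge–Ampère metric for the induced affine structure. This proves, in all dimensions, the collapse picture conjectured by Kontsevich–Soibelman and Gross–Wilson, apart from the topological question of when the skeleton is a sphere.

## 1. Introduction

Let $X$ be a smooth projective family of connected complex $n$-folds over a punctured algebraic curve, with coordinate $t$ at the puncture. Let $\Omega$ trivialize the relative canonical bundle, and let $L$ be relatively ample. We assume semistable reduction, which holds after a finite base change.

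Let $X^{\rm an}$ be the Berkovich space over $\mathbb C((t))$, with $|t|=e^{-1}$. Let $\mathrm{Sk}\subset X^{\rm an}$ be the essential skeleton, and assume $m=\dim\mathrm{Sk}\ge1$. The degeneration is *maximal* if $m=n$.

For complex $t\ne0$ put $T=|\log|t||$. Let $\omega_t\in\frac{\pi}{T}c_1(L)$ be the Ricci-flat Kähler metric on $X_t$, with distance $d_t$ and normalized volume $\mu_t$. In the hybrid topology on $X\sqcup X^{\rm an}$, the measures $\mu_t$ converge to a Lebesgue measure $\mu_0$ on $\mathrm{Sk}$.

For maximal degenerations, the conjectures of [GW, KS] predict the following.

- $X_t$ has a Gromov–Hausdorff limit, which is a Monge–Ampère manifold outside codimension two.
- This limit is the skeleton.
- The collapse is described by a non-archimedean torus fibration with the same affine structure.

**Previous results.** The metric limit is understood for K3 surfaces [GW, OO], for abelian varieties and their finite quotients [GO], and in examples with $m=1$ [SZ]. Nicaise–Xu–Yu [NXY] constructed non-archimedean SYZ fibrations from minimal models. Pille-Schneider [PS] and Yamamoto [Y] constructed ones adapted to toric degenerations. These fibrations depend on auxiliary choices.

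For general degenerations, Li–Tosatti [LT] bounded the diameter and Li [Li3] proved convergence of the potentials. Building on [Li1, Li2] and on the bases of Blum–Liu [BL], Li [Li4] proved the metric SYZ conjecture: the metrics are asymptotically semi-flat over an open subset of $\mathrm{Sk}$ of full measure. Those results do not determine the topology of a Gromov–Hausdorff limit, its uniqueness, or the dimension of its singular set. We settle these three questions.

**Theorem A.** *There are a metric $d$ on $\mathrm{Sk}$, inducing its usual topology, and a continuous retraction $\rho:X^{\rm an}\to\mathrm{Sk}$ with the following properties.*

1. *$(X_t,d_t,\mu_t)\to(\mathrm{Sk},d,\mu_0)$ in the measured Gromov–Hausdorff sense as $t\to0$.*
2. *If $x_t,y_t\in X_t$ converge to $x,y\in X^{\rm an}$ in the hybrid topology, then $d_t(x_t,y_t)\to d(\rho x,\rho y)$.*
3. *$\rho(y)$ is the unique $x\in\mathrm{Sk}$ such that $\|s(y)\|\le\|s(x)\|$ for all sections $s$ of all powers of $L$. Here $\|\cdot\|$ is the non-archimedean Calabi–Yau metric.*

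**Theorem B.** *Suppose $m=n$. Then $(\mathrm{Sk},d,\mathcal H^n)$ is a noncollapsed $\mathrm{RCD}(0,n)$ space. There is a closed set $S$ of Hausdorff dimension at most $n-2$ such that each point outside $S$ has a neighbourhood $V$ and rational functions $F=(F_1,\dots,F_n)$ with the following properties.*

1. *$\xi=\log|F|$ is a chart on $V$. On $\rho^{-1}(V)$ we have $\log|F|=\xi\circ\rho$, and $F$ is an isomorphism onto $\{\log|F|\in\xi(V)\}\subset\mathbb G_m^{n,\rm an}$.*
2. *On $V$, the metric $d$ is locally $\frac12\sum u_{ij}\,d\xi_id\xi_j$, where $u$ is smooth and strictly convex and $\det(u_{ij})$ is constant.*
3. *For small $t$, $F$ maps the region of $X_t$ collapsing to $V$ biholomorphically onto $\{T^{-1}\log|F|\in\xi(V)\}\subset(\mathbb C^*)^n$. In the coordinates $\zeta=T^{-1}\log F$, the forms $\omega_t$ converge smoothly to $i\partial\bar\partial\,u(\operatorname{Re}\zeta)$.*

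*Moreover, $(\mathrm{Sk},d)$ is the metric completion of the Riemannian manifold $\mathrm{Sk}\setminus S$.*

Thus $\rho$ is an affinoid torus fibration outside $S$, and it induces the same integral affine structure as the metric collapse.

By [KX], the limit is homeomorphic to $S^3$ for every maximal degeneration of simply connected Calabi–Yau threefolds. For the Batyrev–Borisov degenerations of [Y] with projective total space, it is homeomorphic to the Gross–Siebert dual intersection complex. We do not prove that the skeleton of a strict Calabi–Yau degeneration is a sphere in higher dimensions.

**Method.** Hörmander's estimate on the complement of a theta divisor yields a sharp Brascamp–Lieb inequality as $t\to0$. The inequality has three uses:

- It shows that theta functions are peak functions for $d_t$.
- Its Prékopa form prevents points of $\mathrm{Sk}$ from being identified in the limit.
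- Its sharp constant forces theta functions to be Gaussian at small scales near regular points, which leads to the codimension-two bound.

The relation between Hörmander's and Prékopa's theorems is due to Berndtsson and Cordero-Erausquin [Be, CE]. Parametrizing theta functions by an Okounkov body, as in §6, follows Li [Li4].

## 2. Conventions and quoted results

Sections, divisors and rational functions are defined over the field of convergent Laurent series. A section of $L^k$ has *degree* $k$. Replacing $L$ by a power only rescales the metrics, so we assume that $L$ is very ample and sufficiently divisible.

Our conventions are $\Delta=2\operatorname{tr}_\omega i\partial\bar\partial$ and $|\nabla g|^2=2|\bar\partial g|_\omega^2$. We write $|x-y|$ for the distance in a fixed piecewise linear embedding of $\mathrm{Sk}$, and $\operatorname{avg}$ for an average.

The hybrid space over a small closed disc is compact. Points defined over convergent Puiseux series are dense in $X^{\rm an}$. Hence every hybrid neighbourhood of a point of $X^{\rm an}$ meets $X_t$ for all small $t$.

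**(F1) The skeleton** [NX]. $\mathrm{Sk}$ is the dual complex of a minimal dlt model with reduced special fibre, and it has pure dimension $m$. If $m=n$, it is a closed pseudomanifold.

Each $m$-simplex corresponds to a normal projective stratum $Y$. Near a general point of $Y$ there are coordinates $(z_0,\dots,z_m,w)$ with $t=z_0\cdots z_m$. After rescaling by a power of $t$, the form $\Omega$ is a unit times $d\log z_1\wedge\dots\wedge d\log z_m\wedge dw$. By adjunction, its residue $\Omega_Y$ has no zeros in codimension one.

**(F2) The measure** [BJ]. We have $\mu_t\to\mu_0$ weakly on the hybrid space. On each $m$-simplex, $\mu_0$ has a positive constant density. If $m=n$, the density is the same on all simplices.

Put $x_l=\log|z_l|/\log|t|$. A *box* is a region $\{x\in P,\ w\in W\}$, where $P$ is a closed ball in the open simplex and $W$ is a small coordinate ball in $Y$. On a box,
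$$\mu_t=(c+o(1))\,|\Omega_Y|^2\,dx\,d\arg z .$$
Finitely many boxes carry all but an arbitrarily small part of the mass.

**(F3) Potentials** [Li3, BFJ1, BFJ2]. Normalize the Hermitian Calabi–Yau metrics on $L|_{X_t}$ suitably. For a nonzero section $s$ of degree $k$, put
$$h_s=-\tfrac1{kT}\log|s|\ \text{ on }X_t,\qquad h_s=-\tfrac1k\log\|s\|\ \text{ on }X^{\rm an}.$$
Then $h_s$ is continuous on the hybrid space, with values in $(-\infty,\infty]$. On $X_t$,
$$i\partial\bar\partial h_s=\omega_t-\tfrac{\pi}{kT}[s=0],\qquad\text{so}\qquad\Delta h_s\le2n. \tag{2.1}$$

The metric $\|\cdot\|$ is a uniform limit of Fubini–Study metrics. The minimum of $h_s$ over $X^{\rm an}$ is attained on $\mathrm{Sk}$. The functions $h_s|_{\rm Sk}$ are Lipschitz for $|x-y|$, uniformly in $s$ and $k$. On each simplex there is a function $u$, independent of $s$, such that $k(u-h_s)$ is a maximum of finitely many integral affine functions. We put
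$$f_s=h_s-\min_{\rm Sk}h_s .$$

**(F4) Theta functions** [BL, Theorem 1.3]. In each degree there is a basis $(\theta_i)$ such that
$$\Big\|\sum a_i\theta_i\Big\|=\max_i\|a_i\theta_i\|\quad\text{on }\mathrm{Sk},\qquad\text{for all }a_i\in\mathbb C((t)).$$
This property survives small $t$-adic perturbations, so we may take the $\theta_i$ convergent. We fix one such basis in each degree and call its members *theta functions*.

**(F5) Ricci curvature.** The diameters of $(X_t,d_t)$ are bounded [LT]. We use the Bishop–Gromov inequality, the Cheng–Yau gradient estimate, and the mean value and weak Harnack inequalities [SC]. The last says that if $g\ge0$ and $\Delta g\le A$ on $B_{2r}$, with $A\ge0$, then
$$\big(\operatorname{avg}_{B_r}g^p\big)^{1/p}\le C\big(\inf_{B_r}g+Ar^2\big), \tag{2.2}$$
where $p>1$ and $C$ depend only on $n$. Subsequential limits are $\mathrm{RCD}(0,2n)$ spaces. Their measures have full support and give zero mass to spheres.

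**(F6) The generic region** [Li2, Li4], used only when $m=n$. There is an open set $U$ of full measure in the open simplices on which $u$ is smooth and $\det D^2u$ is a fixed positive constant. On the standard polyannuli over compact subsets of $U$, the metrics $\omega_t$ converge smoothly, on universal covers, to the semi-flat metric with potential $u$.

Finally, let $\mathcal K$ be the class of continuous real functions $v$ on the hybrid space that are smooth on fibres and satisfy $\omega_t+i\partial\bar\partial v>0$. It contains $0$. For $s$ of degree $k$, and $(\theta_i)$ the basis of that degree, it also contains
$$v_s=\frac1{2kT}\log\Big(|s|^2+|t|^{2N}\sum_i|\theta_i|^2\Big).$$
We have $v_s\ge-h_s$. We take $N$ so large that equality holds on $\mathrm{Sk}$.

## 3. A Brascamp–Lieb inequality

**Lemma 3.1.** *Let $\theta$ be a theta function of degree $k$, and let $\beta>0$. Along a sequence $t\to0$, let $s_t\in H^0(X_t,L^k)$ satisfy*
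$$\int|s_t/\theta|^2e^{-\beta f_\theta}\,d\mu_t\le C .$$
*Then there are bounded constants $c_t$ such that $s_t/\theta-c_t\to0$ in $\mu_t$-measure.*

*Proof.* Write $\theta=\theta_1$ and $s_t=\sum c_{i,t}\theta_i$. We show that $c_t=c_{1,t}$ works.

By (F2), it suffices to treat boxes of the following kind. The ball $P$ avoids the finitely many walls where some $\theta_i$ has two dominant monomials. The ball $W$ avoids the zeros and poles of the leading coefficients. On such a box,
$$\theta_i/\theta_1=t^{e_i}z^{\alpha_i}\big(\varphi_i(w)+O(|t|^\delta)\big).$$
Here $z=(z_1,\dots,z_m)$, $\alpha_i\in\mathbb Z^m$, $e_i\in\mathbb Z$, and $\varphi_i$ is a rational function on $Y$. These data depend only on $P$. Since $\min_ih_{\theta_i}$ is bounded, $f_\theta\le M+o(1)$ on the box, with $M$ independent of $W$.

The functions $\varphi_i$ belonging to one exponent $\alpha$ are linearly independent. Indeed, a relation would produce cancellation in $\sum\lambda_it^{-e_i}\theta_i$, contrary to (F4). Distinct exponents give distinct Fourier modes. So for fixed $x\in P$, the $L^2$ norm of $s_t/\theta$ in the variables $(\arg z,w)$ is uniformly comparable to $\sum_i|c_{i,t}||t|^{e_i+\langle\alpha_i,x\rangle}$. Therefore
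$$\int_P|c_{i,t}|^2|t|^{2e_i+2\langle\alpha_i,x\rangle}\,dx\le C'\qquad\text{for every }i.$$

If $\alpha_i\ne0$, this forces the $i$-th term to tend to zero locally uniformly over the interior of $P$.

If $\alpha_i=0$, then $c_{i,t}t^{e_i}$ is bounded. Let $(\lambda_i)$ be a subsequential limit of these numbers, and put $\varphi=\sum_{\alpha_i=0}\lambda_i\varphi_i$. Fatou's lemma, applied to disjoint unions of balls $W$, gives $\int_Y|\varphi|^2|\Omega_Y|^2<\infty$. Since $\Omega_Y$ has no zeros in codimension one, $\varphi$ has no poles and is therefore constant. As $\varphi_1=1$, linear independence gives $\lambda_i=0$ for $i\ne1$. ∎

**Proposition 3.2.** *Let $\theta$ be a theta function and $\beta>0$. Let $w_t$ be uniformly bounded smooth functions with $\Theta_t=\beta\omega_t+i\partial\bar\partial w_t>0$. Let $\nu_t$ be the probability measure proportional to $e^{-\beta f_\theta-w_t}\mu_t$. Let $g_t$ be uniformly bounded real Lipschitz functions such that $E_t=\int|\bar\partial g_t|^2_{\Theta_t}\,d\nu_t$ is bounded. Then*
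$$\operatorname{Var}_{\nu_t}(g_t)\le E_t+o(1)\qquad(t\to0).$$

*Proof.* On the affine manifold $X_t\setminus\{\theta=0\}$, the weight $\beta f_\theta+w_t$ is smooth and has complex Hessian $\Theta_t$. Apply Hörmander's estimate for $(n,1)$-forms [De, Ch. VIII] to $\bar\partial g_t\wedge\Omega$. It gives a holomorphic function $G_t$ on this manifold with
$$\int|g_t-G_t|^2\,d\nu_t\le E_t .$$

The factor $e^{-\beta f_\theta}$ is a constant times $|\theta|^{\beta/kT}$, and $\beta\le2kT$ for small $t$. So $G_t\theta$ is square integrable and extends to a section of $L^k$ on $X_t$.

By Lemma 3.1, $G_t-c_t\to0$ in $\mu_t$-measure for some bounded $c_t$. Since $\nu_t\le C\mu_t$, the same holds in $\nu_t$-measure. Since $g_t-c_t$ is bounded, we conclude that $\int|g_t-c_t|^2d\nu_t\le E_t+o(1)$. ∎

In particular, taking $w_t=0$ and $\beta=r^{-2}$,
$$\operatorname{Var}_{\nu_t}(g_t)\le\frac{r^2}2\int|\nabla g_t|^2\,d\nu_t+o(1). \tag{3.1}$$

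**Corollary 3.3.** *For a theta function $\theta$, functions $v_0,v_1\in\mathcal K$ and $\beta>0$, the function*
$$\tau\longmapsto\int_{\rm Sk}\exp\big(-\beta\,[\,h_\theta+\max(v_0,v_1-\tau)\,]\big)\,d\mu_0$$
*is log-concave on $\mathbb R$.*

*Proof.* Let $\chi$ be smooth and convex with $0\le\chi'\le\beta$. Put $v=v_1-v_0$ and $w=\beta v_0+\chi(v-\tau)$. Then
$$\Theta_t=(\beta-\chi')(\omega_t+i\partial\bar\partial v_0)+\chi'\,(\omega_t+i\partial\bar\partial v_1)+\chi''\,i\partial v\wedge\bar\partial v>0 .$$
For $g=\chi'(v-\tau)$ this gives $|\bar\partial g|^2_{\Theta_t}\le\chi''(v-\tau)$.

Proposition 3.2 and (F2) now give $\operatorname{Var}_\nu(\chi')\le\int\chi''\,d\nu$, where $\nu$ is the probability measure proportional to $e^{-\beta h_\theta-w}\mu_0$. This says that $\log\int e^{-\beta h_\theta-w}d\mu_0$ has nonpositive second derivative in $\tau$. Finally, let $\chi(a)\to\beta\max(a,0)$ uniformly. ∎

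**Corollary 3.4.** *Let $\theta$ be a theta function and $s$ a nonzero section of any degree. If $h_s\ge h_\theta$ on $\mathrm{Sk}$, with equality on a set of positive measure, then $h_s=h_\theta$ on $\mathrm{Sk}$.*

*Proof.* Take $v_0=v_\theta$ and $v_1=v_s$, and let $\beta\to\infty$. It follows that $\tau\mapsto\mu_0(h_\theta-h_s\le\tau)$ is log-concave. This function equals $1$ for $\tau\ge0$ and jumps at $0$. A log-concave function is continuous in the interior of the set where it is positive, so this one vanishes for $\tau<0$. ∎

## 4. The homeomorphism

**Lemma 4.1.** *For every $x\in X^{\rm an}$ and $\varepsilon>0$ there is a theta function with $f_\theta(x)<\varepsilon$.*

*Proof.* Fubini–Study approximation gives a section $s$ with $f_s(x)<\varepsilon$. Write $s=\sum a_i\theta_i$. By the ultrametric inequality, some term satisfies $h_{a_i\theta_i}(x)\le h_s(x)$. By (F4), $h_{a_i\theta_i}\ge h_s$ on $\mathrm{Sk}$. Hence $f_{\theta_i}(x)\le f_s(x)$. ∎

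**Proposition 4.2.** *There are constants $R,c>0$, depending only on $n$, with the following property. Let $\theta$ be a theta function, let $r>0$, and put*
$$N_t=\int e^{-f_\theta/r^2}d\mu_t,\qquad\nu_t=N_t^{-1}e^{-f_\theta/r^2}\mu_t .$$
*If $x_t\in X_t$ and $f_\theta(x_t)\le r^2$ along a sequence $t\to0$, then eventually*
$$\nu_t(B_{Rr}(x_t))>\tfrac12,\qquad N_t\ge c\,\mu_t(B_{Rr}(x_t)).$$
*In particular, $\{f_\theta\le r^2\}\cap X_t$ has diameter at most $2Rr$ for small $t$.*

*Proof.* We have $f_\theta\ge-o(1)$ on $X_t$. By (2.1), (2.2) and Jensen's inequality,
$$\int_{B_r(x_t)}e^{-f_\theta/r^2}d\mu_t\ge c\,\mu_t(B_r(x_t)).$$
With Bishop–Gromov, this gives the bound on $N_t$ once $R$ is fixed.

Pass to a subsequence along which $a_i=\lim\nu_t(B_{ir}(x_t))$ exists for all $i\ge1$. The last inequality, Bishop–Gromov and the diameter bound give
$$a_1>0,\qquad a_i\le C\,i^{2n}a_1 .$$

Apply (3.1) to the $r^{-1}$-Lipschitz cutoff that equals $1$ on $B_{ir}$ and $0$ outside $B_{(i+1)r}$. We get
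$$a_i(1-a_{i+1})\le\tfrac12(a_{i+1}-a_i).$$
So $a_{i+1}\ge2a_i$ whenever $a_{i+1}\le\frac12$. If $a_R\le\frac12$, then $2^{R-1}\le CR^{2n}$, which is false for a large integer $R=R(n)$.

The last assertion holds because two balls of mass greater than $\frac12$ must meet. ∎

Fix a sequence $t_j\to0$ along which $X_{t_j}$ converges to a compact space $(Z,d)$. Realize this as Hausdorff convergence in one compact metric space.

By Lemma 4.1, for each $l$ finitely many open sets $\{f_\theta<l^{-2}\}$ cover $X^{\rm an}$. Their traces on $X_{t_j}$ are eventually nonempty and have diameter at most $2R/l$. Choose a point in each trace, and pass to a diagonal subsequence along which all these points converge. We obtain a continuous map
$$\Pi:X^{\rm an}\to Z$$
such that points of $X_{t_j}$ tending to $x$ in the hybrid topology tend to $\Pi(x)$. The limit measure is $\Pi_*\mu_0$. It has full support, so $\Pi(\mathrm{Sk})=Z$.

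By Proposition 4.2, $\Pi$ sends all zeros of $f_\theta$ to a single point $z_\theta$, the *peak* of $\theta$. Moreover
$$d(\Pi x,z_\theta)^2\le Cf_\theta(x)\qquad(x\in X^{\rm an}). \tag{4.1}$$

**Proposition 4.3.** *If $x\in\mathrm{Sk}$, $y\in X^{\rm an}$ and $\Pi x=\Pi y$, then $h_s(x)\le h_s(y)$ for every nonzero section $s$.*

*Proof.* Put $v=v_s$ and $z=\Pi x$, and define
$$M(r)=\max\{v(y'):y'\in X^{\rm an},\ d(\Pi y',z)\le r\}.$$
It suffices to prove $M(0)=v(x)$. Suppose instead that $\delta=M(0)-v(x)>0$. Put
$$\eta(r)=M(3Rr)-M(Rr/2)+r^2 .$$
Since $M$ is bounded and monotone,
$$\sum_i\eta(2^{-i})<\infty . \tag{4.2}$$

Fix a small $r$, and write $M=M(3Rr)$, $\eta=\eta(r)$ and $E=\Pi^{-1}B_{Rr}(z)$. Apply (2.2) to $M+o(1)-v$ on $X_{t_j}$ and pass to the limit. This gives
$$\int_E(M-v)\,d\mu_0\le C\eta\,\mu_0(E).$$

Choose $\theta$ with $f_\theta(x)<r^2$. Let $\nu$ be the probability measure proportional to $e^{-f_\theta/r^2}\mu_0$. Proposition 4.2 gives $\nu(E)\ge\frac12$ and $\nu\le C\mu_0/\mu_0(E)$. By Chebyshev's inequality there is $A=A(n)$ with
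$$\nu(M-A\eta\le v\le M)\ge\tfrac14 .$$

By Corollary 3.3, the function
$$\Phi(\tau)=\int e^{-(v-\tau)_+/r^2}d\nu\le1$$
is log-concave. Since $\eta\ge r^2$, the previous inequality gives
$$\Phi(M)-\Phi(M-(A+1)\eta)\ge\tfrac14(1-e^{-1}).$$
For small $r$ we have $(A+1)\eta\le\delta\le M-v(x)$. Concavity of $\log\Phi$ then yields
$$\log\Phi(v(x))\le-c\,\delta/\eta .$$

On the other hand, the uniform Lipschitz bound in (F3) gives $f_\theta\le Cr^2$ and $v\le v(x)+Cr^2$ on $\{x'\in\mathrm{Sk}:|x'-x|\le r^2\}$. This set has measure at least $cr^{2m}$, and the normalizing integral of $\nu$ is at most $1$. So $\Phi(v(x))\ge cr^{2m}$.

Together these give $\eta(r)\ge c\,\delta/|\log r|$ for all small $r$, which contradicts (4.2). ∎

The functions $h_s$ separate the points of $\mathrm{Sk}$. Hence $\Pi|_{\rm Sk}$ is injective, and so it is a homeomorphism onto $Z$. We identify $Z$ with $\mathrm{Sk}$ and write $\rho$ for the retraction $\Pi$.

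By Proposition 4.3, $\rho(y)$ has the property in Theorem A(3). Suppose $x\in\mathrm{Sk}$ also has it. Choose theta functions with $f_\theta(y)\to0$. Then $f_\theta(x)\to0$, and (4.1) gives $x=\rho(y)$. This proves A(3), and shows that $\rho$ does not depend on the sequence $t_j$.

## 5. Uniqueness of the limit

Let $\mathcal E(g)=\int|\nabla g|^2d\mu_0$ be the Dirichlet form of $(\mathrm{Sk},d,\mu_0)$, and let $\boldsymbol\Delta$ be its measure-valued Laplacian.

We use the following consequence of spectral convergence [CC]. Let $w$ be a continuous real function on the hybrid space with $\Delta w\le A$ on the fibres. Then the fibrewise energies of $w$ are bounded, and the measures $(\Delta w)\mu_t$ have total variation at most $2A$. Testing against converging eigenfunctions shows that $w|_{\rm Sk}\in W^{1,2}$ and
$$(\Delta w)\mu_{t_j}\to\boldsymbol\Delta(w|_{\rm Sk}). \tag{5.1}$$

*Proof of Theorem A(1) and A(2).* Let $d,d'$ be two subsequential limit metrics on $\mathrm{Sk}$, with Dirichlet forms $\mathcal E,\mathcal E'$. It remains to prove $d=d'$.

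Consider functions
$$w=\min_i\,(c_i+f_{\theta_i}/\tau),$$
where $\tau>0$, $c_i\in\mathbb R$, and the finitely many theta functions $\theta_i$ have no common zero. The measure $(\Delta w)\mu_t$ is a linear combination of $\mu_t$ and the mixed Monge–Ampère measure of one Fubini–Study metric and $n-1$ copies of the Calabi–Yau metric.

Such mixed measures converge on the hybrid space as $t\to0$. This is Favre's theorem [Fa], which extends to uniform limits of Fubini–Study metrics by the Chern–Levine–Nirenberg inequality; see [Li3, §2]. By (5.1), $\boldsymbol\Delta w$ is the image of the hybrid limit under $\rho$, so it is the same for $d$ and $d'$. Hence $\mathcal E=\mathcal E'$ on the linear span of these functions.

Let $g$ be $1$-Lipschitz for $d$. Cover $X^{\rm an}$ by finitely many sets $\{f_{\theta_i}<\tau^2\}$, and put
$$w_\tau=\min_i\big(g(z_{\theta_i})+f_{\theta_i}/\tau\big).$$
By (4.1), $|w_\tau-g|\le C\tau$ on $\mathrm{Sk}$. The measure $\boldsymbol\Delta w_\tau$ has total variation at most $4n/\tau$. So $\mathcal E(w_\tau,w_\tau-g)\le C$, and $\mathcal E(w_\tau)$ is bounded as $\tau\to0$.

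By Mazur's lemma, convex combinations of the $w_\tau$ converge to $g$ in $W^{1,2}(d)$. Lower semicontinuity of $\mathcal E'$ gives $\mathcal E'(g)\le\mathcal E(g)$. By density of Lipschitz functions and by symmetry, $\mathcal E=\mathcal E'$.

The distance of an RCD space is the intrinsic distance of its Dirichlet form [AGS]. Hence $d=d'$. ∎

Formula (5.1) also holds for $w=f_s$. Indeed, $f_s$ is uniformly integrable by (2.2), and on $\mathrm{Sk}$ it agrees with $-v_s$ up to a constant. By (2.1),
$$\boldsymbol\Delta f_s=2n\mu_0-\frac ck\,\sigma_{\operatorname{div}s},\qquad\sigma_D=\lim T^{n-1}[D_t]\wedge\omega_t^{n-1}. \tag{5.2}$$
Here $c>0$ is a fixed constant. The limit $\sigma_D$ is a measure on $\mathrm{Sk}$, taken along a subsequence if necessary.

**Lemma 5.1.** *For an effective divisor $D$, the support of $\sigma_D$ is $\rho(D^{\rm an})$.*

*Proof.* The support is clearly contained in $\rho(D^{\rm an})$. For the converse, by density it suffices to treat a closed point $x\in D^{\rm an}$ defined over convergent Puiseux series.

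Choose sections $s_i$ of one degree $k$ with common zero locus $x$, and put $v=\max_i(-h_{s_i})$. For small $r$, choose $f=f_\theta$ with $f(x)<r^2$. By compactness there is $M$ such that $\{v\le1-M\}\subset\{f<r^2\}$ on $X_t$ for all small $t$.

The measure $(\omega_t+i\partial\bar\partial v)^{n-1}\wedge[D_t]$ has mass at least $(\pi/kT)^{n-1}$ at the poles of $v$ [De, Ch. III]. Put $v_M=\max(v,-M)$. By Stokes' theorem, the corresponding measure for $v_M$ has at least this mass in $\{f<r^2\}$.

Choose $0<\varepsilon\le\frac12$ with $\varepsilon|v_M|\le r^2$, and put
$$\varphi=(1-\varepsilon)\max(-f,-1)+\varepsilon v_M+2r^2 .$$
Then $\{f<r^2\}\subset\{\varphi>0\}\subset\{f<6r^2\}$. The Bedford–Taylor comparison principle on a resolution of $D_t$ gives
$$\int_{D_t\cap\{f<6r^2\}}\omega_t^{n-1}\ \ge\int_{D_t\cap\{\varphi>0\}}(\omega_t+i\partial\bar\partial\varphi)^{n-1}\ \ge\ \Big(\frac{\varepsilon\pi}{kT}\Big)^{n-1}.$$
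By Proposition 4.2, $\sigma_D$ gives positive mass to the closed ball of radius $Cr$ about $\rho(x)$. ∎

## 6. Theta functions near regular points

From now on $m=n$.

### 6.1. Noncollapsing

By (F6), $\rho$ agrees over $U$ with the standard retraction of a polyannulus. On $U$ the metric $d$ is locally $\frac12D^2u$, affine functions are harmonic, $\Delta u=2n$, and $\mu_0$ is a constant multiple of the Riemannian volume.

So $\mathrm{Sk}$ has essential dimension $n$, and the Laplacian equals the trace of the Hessian almost everywhere. By [BGHZ], an RCD space with these properties is a noncollapsed $\mathrm{RCD}(0,n)$ space, with $\mu_0=c\,\mathcal H^n$.

Let $\mathcal R$ be the set of points with tangent cone $\mathbb R^n$. If some tangent cone were a half-space, then by [BNS] some open set would be a topological manifold with nonempty boundary. This is impossible in a closed pseudomanifold. The stratification theorem [DG] therefore gives
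$$\dim_{\mathcal H}(\mathrm{Sk}\setminus\mathcal R)\le n-2. \tag{6.1}$$

If $y_j\to y\in\mathcal R$ and $r_j\to0$, then $(\mathrm{Sk},d/r_j,y_j)\to(\mathbb R^n,0)$, by Bishop–Gromov and volume rigidity [DG]. We call this a *blow-up at $y$*.

### 6.2. Slopes

Let $\Sigma\subset\mathrm{Sk}$ be the union of the rational affine subspaces of codimension at least two in all simplices. A point $y\notin\Sigma$ lies on at most one rational hyperplane, possibly a common facet of two simplices. Call $y$ *generic* if it lies on none.

For $y\notin\Sigma$, choose coordinates $x=(x_1,x')$ centred at $y$ in which the hyperplane, if any, is $\{x_1=0\}$. We require them to be affine with unimodular linear part on each of two half-balls $N_\pm=\{\pm x_1\ge0\}$. At generic points we use translated simplex coordinates.

Fix a nonzero section $s_*$ of degree one, and take $u=h_{s_*}-h_{s_*}(y)$ as reference function. Shrink $N_\pm$ so that $u$ differs there from the function in (F3) by an affine function.

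For $s$ of degree $k$, the function $u-f_s$ is then convex on $N_\pm$. Near $y$ it is affine on each half, with gradient $q^\pm(s)\in k^{-1}\mathbb Z^n$. The two gradients have the same last $n-1$ components $q'$. They are bounded independently of $s$, by (F3).

Fix a side, and let $Q$ be the set of these *slopes* for all theta functions. Convexity on $Q$ always refers to rational convex combinations.

**Lemma 6.1.**

1. *The function $f_\theta|_{\rm Sk}$ depends only on the slope $q$ of $\theta$. We denote it by $f_q$ and its peak by $z_q$.*
2. *$Q$ is convex. For each $x\in\mathrm{Sk}$, the function $q\mapsto f_q(x)-f_q(y)$ is concave. The function $q\mapsto f_q(y)$ is convex.*
3. *Let $P$ be a compact subset of the interior of $\overline Q$. For large $k$, every point of $P\cap k^{-1}\mathbb Z^n$ is the slope of a theta function of degree $k$.*

*Proof.* Distinct theta functions of the same degree have distinct slopes. Otherwise their ratio, times a power of $t$, would have absolute value one at some generic point. The residue field there is $\mathbb C$, so a linear combination would violate (F4).

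Now expand a nonzero section $s$ in the theta basis. By (F4), $h_s$ is the minimum of the functions $h_{a_i\theta_i}$ on $\mathrm{Sk}$. So one term satisfies
$$h_{a_i\theta_i}\ge h_s\text{ on }\mathrm{Sk},\quad\text{with equality near }y\text{ on the chosen side}. \tag{6.2}$$

Apply this to $s=\theta^l$, where $\theta$ has degree $k$. By Corollary 3.4, the theta function of degree $lk$ with the same slope as $\theta$ has the same function $f$. Passing to a common degree proves (1).

Applying (6.2) to $s=\theta^l\theta'^{\,l'}$ proves the first two claims of (2). The third follows from $f_q(y)=\max_x\big(f_q(y)-f_q(x)\big)$.

By (6.2), the pairs $(kq,k)$ coming from theta functions form a semigroup. It generates $\mathbb Z^{n+1}$, because it contains $(0,1)$ and each coordinate $z_l$ is a ratio of sections. Such a semigroup contains all sufficiently large lattice points of any closed cone inside the interior of its cone [KK, Theorem 1.6]. This proves (3). ∎

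### 6.3. Gaussian blow-ups

**Proposition 6.2.** *In a blow-up at $y\in\mathcal R$, suppose that $z_{\theta_j}\to z$ and $x_j\to x$ in $\mathbb R^n$. Then*
$$r_j^{-2}f_{\theta_j}(x_j)\to|x-z|^2 .$$

*Proof.* We work in the rescaled spaces and put $f_j=r_j^{-2}f_{\theta_j}$.

*Step 1: convergence in measure.* Put $g_j=e^{-f_j/2}\le1$. By (4.1), these functions have uniform Gaussian decay. Testing $\boldsymbol\Delta f_j\le2n$ against $e^{-f_j}$ gives
$$\int|\nabla g_j|^2\le\frac n2\int g_j^2 .$$
By Rellich compactness under measured Gromov–Hausdorff convergence, a subsequence converges in $L^2$ to some $g\in W^{1,2}(\mathbb R^n)$ satisfying the same inequality. By (2.2), $\operatorname{avg}_{B_a(z)}g\ge e^{-Ca^2}$ for every $a>0$.

By (3.1), every $1$-Lipschitz function has variance at most $\frac12$ for the probability measure proportional to $g_j^2$. Apply this to functions converging to the coordinates of $\mathbb R^n$. If $b$ is the barycentre of $g^2$, we get
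$$\int|x-b|^2g^2\le\frac n2\int g^2 .$$

So equality holds in Heisenberg's inequality
$$\int|x-b|^2g^2\cdot\int|\nabla g|^2\ \ge\ \frac{n^2}4\Big(\int g^2\Big)^2,$$
and $g$ is a multiple of $e^{-|x-b|^2/2}$. Since $g\le1$ and $g(z)=1$, we have $g=e^{-|x-z|^2/2}$. Thus $f_j\to|\cdot-z|^2$ locally in measure.

*Step 2: the lower bound.* Let $a<|x-z|^2$. The functions $(a-f_j)_+$ are bounded, have Laplacian at least $-2n$, and tend to zero in measure near $x$. The mean value inequality on small balls gives $\liminf f_j(x_j)\ge a$.

*Step 3: peaks are almost affine in the slope.* Let $y_j'\notin\Sigma$ stay at bounded rescaled distance from $y_j$. Let $P_j$ be a convex set of slopes at $y_j'$ on which $f_q(y_j')\le Cr_j^2$. Let $Z_j(q)\in\mathbb R^n$ be the image of $z_q$ under the Gromov–Hausdorff approximation. It is bounded on $P_j$, by (4.1). We claim that there are affine maps $A_j$ with
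$$\sup_{P_j}|Z_j-A_j|\to0. \tag{6.3}$$

Take any rational convex combinations $q_j=\lambda_jq^1_j+(1-\lambda_j)q^2_j$ in $P_j$. Pass to a subsequence along which $\lambda_j\to\lambda$ and the peaks of $q_j,q_j^1,q_j^2$ converge to $z^0,z^1,z^2$. Lemma 6.1(2) and Step 1 give
$$\lambda|x-z^1|^2+(1-\lambda)|x-z^2|^2-|x-z^0|^2\le C\qquad\text{for all }x\in\mathbb R^n .$$
The left side is affine in $x$, so $z^0=\lambda z^1+(1-\lambda)z^2$. Hence $Z_j$ preserves convex combinations up to a uniform error $o(1)$.

Choose a simplex with vertices in $P_j$ whose volume, in the affine hull of $P_j$, is at least half the supremum. Let $A_j$ interpolate $Z_j$ at its vertices. Then $Z_j-A_j=o(1)$ on the simplex. Each $q\in P_j$ has barycentric coordinates in $[-2,2]$. So $(q+(2n+2)b_j)/(2n+3)$ lies in the simplex, where $b_j$ is its barycentre. This proves (6.3).

*Step 4: the upper bound.* By Lemma 4.1, choose a rescaled function $f^0_j$ of the same kind with $f^0_j(x_j)\to0$. Its peak tends to $x$. Choose also $f^1_j,\dots,f^{n+1}_j$ whose peaks tend to the vertices $z^i$ of a simplex containing $x$ in its interior.

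By Step 1 there are generic points $y'_j\to0$ at which $f_j$, $f_j^0$ and $f_j^i$ tend to $|z|^2$, $|x|^2$ and $|z^i|^2$ respectively. Let $q_j,q_j^0,q_j^i$ be their slopes at $y'_j$. Apply (6.3) to the convex hull of these slopes. The map $A_j$ is invertible for large $j$, because the $z^i$ are affinely independent.

For a small fixed rational $\lambda>0$ we therefore have convex combinations
$$q^0_j=\lambda q_j+\sum_{i\ge1}\lambda_{i,j}\,q^i_j,\qquad\lambda_{i,j}\to\lambda_i>0,\qquad x=\lambda z+\sum_{i\ge1}\lambda_iz^i .$$
Lemma 6.1(2) gives
$$\lambda f_j(x_j)+\sum\lambda_{i,j}f^i_j(x_j)\le\lambda|z|^2+\sum\lambda_i|z^i|^2-|x|^2+o(1).$$
The right side equals $\lambda|x-z|^2+\sum\lambda_i|x-z^i|^2+o(1)$. Applying Step 2 to the $f^i_j$ yields $\limsup f_j(x_j)\le|x-z|^2$. ∎

For a base point $y'\notin\Sigma$ and a side, define the convex sets
$$K_r=\{q\in Q:f_q(y')\le r^2\}.$$

**Corollary 6.3.** *Let $y\in\mathcal R$ and $\varepsilon>0$. There is $r_0>0$ such that the following holds for all $y'\notin\Sigma$ near $y$ and all $r\le r_0$. The set $\overline{K_{r/2}}$ lies in the interior of $\overline{K_r}$, and it lies in a translate of $(\frac12+\varepsilon)\overline{K_r}$.*

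*Proof.* Take any sequences $y'_j\to y$ and $r_j\to0$. Blow up about $y_j'$ and apply (6.3) to $K_{r_j}$. Peaks are dense, by Lemma 4.1 and (4.1). So Proposition 6.2 shows that the convex sets $A_j\overline{K_{r_j}}$ and $A_j\overline{K_{r_j/2}}$ converge to the closed balls of radii $1$ and $\frac12$ about $0$. In particular $A_j$ is eventually invertible, and both assertions hold for large $j$. ∎

For $y\in\mathcal R\setminus\Sigma$ and each side, the sets $\overline{K_r}$ are therefore neighbourhoods of a point $p^\pm(y)$, and they shrink to it as $r\to0$. By convexity, $K_r$ contains every rational point in the interior of $\overline{K_r}$. In particular, $p^\pm(y)$ is an interior point of $\overline Q$.

**Corollary 6.4.** *Let $y\in\mathcal R$ and $\varepsilon>0$. For $x,\tilde x$ near $y$,*
$$C^{-1}|x-\tilde x|^{1+\varepsilon}\le d(x,\tilde x)\le C|x-\tilde x|^{1-\varepsilon}.$$

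*Proof.* Iterating Corollary 6.3 gives $\operatorname{diam}K_r\le Cr^{1-\varepsilon}$, uniformly at generic points near $y$.

For the upper bound we may assume that $x$ and $\tilde x$ lie in one simplex and that $x$ is generic. Then all but countably many points of the segment $[x,\tilde x]$ are generic. Let $r$ be the $d$-diameter of the segment, attained at points $a,b$. Choose theta functions with $f_\theta(a),f_{\theta'}(b)\ll r^2$.

By (4.1), $f_\theta-f_{\theta'}$ changes by at least $cr^2$ between $a$ and $b$. By Proposition 6.2, both functions are at most $Cr^2$ on the segment. So at its generic points their slopes differ by at most $Cr^{1-\varepsilon}$. Hence $r^2\le Cr^{1-\varepsilon}|x-\tilde x|$, which gives the upper bound.

For the lower bound, put $r=d(x,\tilde x)$ and $a=cr^{1/(1-\varepsilon)}$. By the upper bound, $B_{2r}(x)$ contains the Euclidean $a$-neighbourhood in $\mathrm{Sk}$ of a geodesic from $x$ to $\tilde x$. So
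$$c\,|x-\tilde x|\,a^{n-1}\le\mu_0(B_{2r}(x))\le Cr^n .$$
Since $\varepsilon$ is arbitrary, the lower bound follows. ∎

The set $\Sigma$ is a countable union of polytopes of dimension at most $n-2$. So Corollary 6.4 gives
$$\dim_{\mathcal H}(\mathcal R\cap\Sigma)\le n-2. \tag{6.4}$$

## 7. Proof of Theorem B

### 7.1. The local structure

Fix $y\in\mathcal R\setminus\Sigma$. On each side, choose a simplex with vertices in $Q$ that contains $p^\pm(y)$ in its interior. Choose $r$ so small that these simplices contain the respective sets $K_r$. Shrink $N_\pm$ so that $u-f_q$ is affine on $N_\pm$ for each of the finitely many vertices $q$.

Then every theta function with $f_\theta(y)\le r^2$ satisfies
$$f_\theta(x)=f_\theta(y)+u(x)-\langle q^\pm(\theta),x\rangle\qquad(x\in N_\pm). \tag{7.1}$$
Here "$\ge$" follows from concavity in the slope, and "$\le$" follows from convexity of $u-f_\theta$ in $x$. The neighbourhood $N_+\cup N_-$ does not depend on $\theta$.

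By Lemma 6.1(1), the correspondence $q=q^+\mapsto q^-$ is a bijection. It matches the sets $K_r$ on the two sides, and it has the form $q^-=(\lambda(q),q')$.

Apply Lemma 6.1(2), for the side $+$, to (7.1) at a point with $x_1<0$. This shows that $\lambda$ is concave near $p^+(y)$, so it extends continuously to real $q$. By Lemma 6.1(3), $k\lambda(q)\in\mathbb Z$ for all large $k$ with $kq\in\mathbb Z^n$. Taking differences, this holds for all such $k$.

We now use a theorem of Kedlaya [Ke, Theorem 2.4.2]. A continuous convex function on a rational polytope, whose value at each rational point $q$ lies in $\mathbb Z+\sum\mathbb Zq_i$, is a maximum of finitely many integral affine functions. So $\lambda$ is piecewise integral affine near $p^+(y)$.

The same argument applies to the inverse map. Hence $\partial\lambda/\partial q_1=\pm1$ on each piece, and the sign is constant by injectivity. Thus
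$$\lambda(q)=\pm q_1+\ell(q'),$$
where $\ell$ has finitely many integral affine pieces. Let $p'(y)\in\mathbb R^{n-1}$ be the common tangential part of $p^\pm(y)$. Call $y$ *plain* if $\ell$ is affine near $p'(y)$. Generic points of $\mathcal R$ are plain.

**Lemma 7.1.** *The points of $\mathcal R\setminus\Sigma$ that are not plain form a set of Hausdorff dimension at most $n-2$.*

*Proof.* These points lie on countably many rational hyperplanes. Fix one of them, $H$, and work near a point $y\in H\cap\mathcal R\setminus\Sigma$.

Let $\tilde y$ be another such point close to $y$. By the uniform Lipschitz bound, (7.1) applies to all $\theta$ for which $f_\theta(\tilde y)$ is small. So $p^\pm(\tilde y)$ is close to $p^\pm(y)$, and $\tilde y$ has the same function $\ell$. If $\tilde y$ is not plain, then $p'(\tilde y)$ lies in a fixed finite union of hyperplanes of $\mathbb R^{n-1}$.

For two such points $y_1,y_2$, choose theta functions with $f_{\theta_i}(y_i)\to0$. Then (4.1) and (7.1) give
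$$c\,d(y_1,y_2)^2\le\langle p'(y_1)-p'(y_2),\,y_1-y_2\rangle .$$
By Corollary 6.4, on a neighbourhood of $y$ depending on $\varepsilon$,
$$d(y_1,y_2)^{1+\varepsilon}\le C\,|p'(y_1)-p'(y_2)| .$$
So the set has dimension at most $(1+\varepsilon)(n-2)$ there. Take a countable cover and let $\varepsilon\to0$. ∎

### 7.2. Plain points are smooth

**Proposition 7.2.** *Every plain point has a neighbourhood satisfying (1)–(3) of Theorem B.*

*Proof. The chart.* At a plain point $y$, formula (7.1) takes the form
$$f_q(x)=f_q(y)+\tilde u(x)-\langle q,\xi(x)\rangle . \tag{7.2}$$
It holds for $x$ in a neighbourhood $V$ of $y$ and for rational $q$ in a closed cube $P$ centred at $p^+(y)$. The map $\xi$ is continuous, and it is linear and unimodular on each side. The function $\tilde u-u$ is linear on each side.

Let $\frac12P$ be the concentric cube of half the size. Shrink $V$ so that for each $x\in V$ there are slopes $q\in\frac12P$ with $f_q(x)\to0$. Let $p_x$ be a limit of such slopes. By (4.1),
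$$\tilde u(\tilde x)-\tilde u(x)-\langle p_x,\xi(\tilde x)-\xi(x)\rangle\ge c\,d(x,\tilde x)^2\qquad(x,\tilde x\in V).$$
Adding the same inequality with $x$ and $\tilde x$ exchanged shows that $\xi$ is injective. So $\xi$ is a chart. We take $\xi(V)$ convex. The inequality then says that $\tilde u$ is a strictly convex function of $\xi$.

*These theta functions have no zeros over $V$.* Put $\sigma_q=2n\mu_0-\boldsymbol\Delta f_q\ge0$. By (7.2), $\sigma_q|_V$ is affine in $q\in P$. Positivity therefore gives
$$\sigma_{\tilde q}\le4\sigma_q\ \text{ on }V\qquad\text{for }\tilde q\in P,\ q\in\tfrac12P .$$

Given a ball $B_a(x)\subset V$, choose $q\in\frac12P$ with $f_q(x)\le a^2$. Test $\sigma_q$ against a cutoff on $B_{2a}(x)$ with Laplacian bounded by $Ca^{-2}$ [CC], and use (2.2). This gives $\sigma_q(B_a(x))\le C\mu_0(B_a(x))$. Hence $\sigma_{\tilde q}|_V$ is absolutely continuous with respect to $\mu_0$.

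By §6.1 and (7.2), $\sigma_{\tilde q}$ vanishes on $U\cap V\setminus\{x_1=0\}$, which has full measure in $V$. So $\sigma_{\tilde q}|_V=0$. By (5.2) and Lemma 5.1, theta functions with slope in $P$ have no zeros on $\rho^{-1}(V)$.

*The torus coordinates.* By Lemma 6.1(3), choose $\theta_0,\dots,\theta_n$ of one large degree $k$, with slopes $q_0$ and $q_0+e_i/k$ in $P$. Put $F_i=\theta_i/\theta_0$. After translating $\xi$, we have $\log|F|=\xi$ on $V$.

On the regions of $X_t$ converging to compact subsets of $V$, the functions $h_{\theta_i}$ are bounded and satisfy $\Delta h_{\theta_i}=2n$. By the gradient estimate they are uniformly Lipschitz. Hence $h_{\theta_i}=h_{\theta_i}\circ\rho$ on $\rho^{-1}(V)$, and $\log|F|=\xi\circ\rho$ there.

Define a rational function $J$ by
$$d\log F_1\wedge\dots\wedge d\log F_n=J\,\Omega .$$
It has no poles on $\rho^{-1}(V)$. At generic points of $V$, the dominant monomials of the $F_i$ form a unimodular system. So $|J|=1$ on $V$.

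Write $J$ as a ratio of sections. By (5.2), its zero divisor and its polar divisor have the same measure $\sigma$ on $V$. The polar measure vanishes on $V$, so Lemma 5.1 shows that $J$ has no zeros on $\rho^{-1}(V)$.

Thus $F$ is étale on $\rho^{-1}(V)$. It is proper over the connected domain $\{\log|F|\in\xi(V)\}$, because $\rho$ is proper. So it is a finite covering.

Now shrink $V$ slightly. On the corresponding region of $X_t$, the function $J$ has no zeros, and $T^{-1}\log|F|$ converges uniformly to $\xi$. So $F$ is also a finite covering of $\{T^{-1}\log|F|\in\xi(V)\}$ for small $t$.

Both degrees can be computed over a small ball in $U\cap V$ around a generic point. There the source is a standard polyannulus, and $F$ is a unimodular monomial map up to factors $1+O(|t|^\delta)$. Both degrees are therefore one. This proves (1) and the first part of (3).

*The metric.* On these complex polyannuli, $J$ has no zeros and $\log|J|=o(T)$. So its winding numbers vanish. The Laurent expansion of $\log J$ gives $J=c_t(1+O(|t|^\delta))$ on smaller polyannuli. Comparison over $U$ shows that $|c_t|$ has a positive limit.

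In the coordinates $\zeta=T^{-1}\log F$, the potential $h_{\theta_0}$ of $\omega_t$ therefore solves a complex Monge–Ampère equation whose right side converges smoothly to a positive constant. The potentials converge uniformly to $\tilde u(\operatorname{Re}\zeta)$ plus an affine function.

By Bedford–Taylor continuity, $\det D^2\tilde u$ is a positive constant in the sense of Alexandrov. Since $\tilde u$ is strictly convex, it is smooth [Ca]. Savin's small perturbation theorem [Sa], applied as in [Li1, Li2], upgrades the convergence to $C^\infty_{\rm loc}$. This proves (2) and (3), with $\tilde u$ as the potential. ∎

*End of the proof of Theorem B.* Let $S$ be the set of points that have no neighbourhood satisfying (1)–(3). It is closed, and by Proposition 7.2 it contains no plain point. By (6.1), (6.4) and Lemma 7.1,
$$\dim_{\mathcal H}S\le n-2 .$$

In a noncollapsed $\mathrm{RCD}(0,n)$ space, a point outside a closed $\mathcal H^{n-1}$-null set is joined to almost every point by a minimizing geodesic avoiding that set [KM, Appendix A]. Hence the length metric of $\mathrm{Sk}\setminus S$ equals $d$, and its completion is $\mathrm{Sk}$. ∎
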